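\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathcal Q}
\newcommand{\id}{\operatorname{id}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Isometric Immersions in Intermediate Codimension]{Isometric $C^{1,\alpha}$-Immersions and Extensions in Intermediate Codimension}
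\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every short immersion of a compact Riemannian $n$-manifold into $\R^{n+k}$, $1\le k\le n$, is a uniform limit of isometric $C^{1,\alpha}$-immersions whenever $\alpha<\frac{k+m}{2n-k+m}$, where $m=\min\{k,\lfloor\frac{n-k}2\rfloor\}$. The gain $m$ comes from using part of the metric defect as additional codimension. The bound reaches $\frac12$ as soon as $k\ge\frac35n$, and in this range $\frac12$ is the critical exponent for one-sided isometric extensions.
\end{abstract}

\maketitle

\section{Introduction}
Let $(M,g)$ be a smooth Riemannian manifold of dimension $n\ge2$ and let $g_0$ be the Euclidean metric of $\R^{n+k}$. An immersion $u:M\to\R^{n+k}$ is \emph{isometric} if
\begin{equation}\label{iso}
u^*g_0=g,
\end{equation}
and \emph{short} if $g-u^*g_0$ is positive definite. Although \eqref{iso} has $s_n=n(n+1)/2$ equations, Nash \cite{nash} and Kuiper \cite{kuiper} showed that for compact $M$ and any $k\ge1$, every short immersion (embedding) is a uniform limit of isometric $C^1$-immersions (embeddings). For $k<n$ this fails in the class $C^2$: the unit sphere cannot even be fitted into a smaller ball \cite{jac73}. One would like to know for which $\alpha$ the theorem holds in $C^{1,\alpha}$. For surfaces in $\R^3$ it fails when $\alpha>2/3$, by Borisov's rigidity theorem (see \cite{cds}), and Gromov \cite{gromov} has suggested $1/2$ as the threshold.

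In codimension one, the local exponent $1/(1+2s_n)$ announced by Borisov was established by Conti, De Lellis and Sz\'ekelyhidi \cite{cds}. It was raised to $1/5$ for $n=2$ in \cite{dis}, to $1/(n^2-n+1)$ by Cao, Hirsch and Inauen \cite{chi}, and to $1/(2n-1)$ by Inauen \cite{inauen}. In large codimension every $\alpha<1$ is possible, as K\"all\'en showed \cite{kallen}. On domains $k\ge s_n-n+1$ suffices for this \cite{lewicka,chil}. Much less is known in between. Lewicka and Li \cite{ll} obtain $1/(1+2s_n/k)$. For $k=n$, Cao and Sz\'ekelyhidi \cite{cs23} and Zhao \cite{zhao} obtain $1/(n+2)$ and $1/(n+1)$ respectively. A recent overview is given in \cite{il}. For $n\ge3$ and $k\le n$, none of these exponents exceeds $1/(n+1)$.

The exponent $1/2$ has a definite meaning in the extension problem. Here an isometric immersion $f$ of a hypersurface $\Sigma\subset M$ is given, and one looks for a solution of \eqref{iso} near $\Sigma$ which restricts to $f$. Jacobowitz \cite{jac74} found a necessary condition for $C^2$-extensions. Hungerb\"uhler and Wasem \cite{hw} showed that $C^1$-extensions to one side of $\Sigma$ can exist when it is violated, and H\"older versions followed in \cite{cs19}. De Lellis and Inauen \cite{di} and Cao and Inauen \cite{ci} proved that the condition is necessary again for $\alpha>1/2$, and that it can be violated for every $\alpha<1/2$ in high codimension ($k\ge n(n+1)$ in \cite{ci}).

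We show that $1/2$ is reached in both problems with $k\ge 3n/5$.

\subsection{Main Results}
\begin{definition}
For $1\le k\le n$ let $m=\min\{k,\lfloor (n-k)/2\rfloor\}$ and
\[
\alpha(n,k)=\frac{k+m}{2n-k+m}.
\]
\end{definition}
Thus $\alpha(n,k)=k/n$ if $k\le n/3$, and $\alpha(n,k)=(n+k)/(5n-3k)$ if $k\ge n/3$ and $n-k$ is even. We have $\alpha(n,k)\ge1/2$ exactly when $k\ge3n/5$, and $\alpha(n,n)=1$.

\begin{theorem}[$h$-Principle]\label{main}
Let $M$ be compact and $\alpha<\alpha(n,k)$. Every short immersion $u:M\to\R^{n+k}$ is a uniform limit of isometric $C^{1,\alpha}$-immersions. If $u$ is an embedding, these can be chosen to be embeddings.
\end{theorem}

Let $\Sigma\subset M$ be a closed two-sided hypersurface with signed distance function $t$, and let $A(X,Y)=g(\nabla_XY,\partial_t)$ be its second fundamental form. Let $f:\Sigma\to\R^{n+k}$ be a smooth isometric immersion with second fundamental form $\bar A$. Jacobowitz' condition asks for a unit normal field $\zeta$ along $f$ with $\langle\bar A,\zeta\rangle=A$.

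\begin{theorem}[Extensions]\label{ext}
Let $\zeta$ be a smooth unit normal field along $f$, and let $\alpha<\alpha(n,k)$.
\begin{enumerate}[\rm(a)]
\item If $\langle\bar A,\zeta\rangle-A$ is positive definite and $\alpha<1/2$, then $f$ extends to an isometric $C^{1,\alpha}$-immersion $v$ of $\{0\le t\le t_0\}$ for some $t_0>0$.
\item If $\langle\bar A,\zeta\rangle=A$, and $\langle\bar A,\zeta'\rangle$ is positive definite for some smooth normal field $\zeta'\perp\zeta$, then $f$ extends to an isometric $C^{1,\alpha}$-immersion $v$ of $\{|t|\le t_0\}$ for some $t_0>0$.
\end{enumerate}
In both cases $\partial_tv=\zeta$ on $\Sigma$, and $v$ can be chosen to be an embedding if $f$ is one.
\end{theorem}

Part (a) should be compared with the following result \cite[Theorem 1.1(1)]{ci}.

\begin{theorem}[Cao--Inauen]\label{rigid}
Let $M$ be compact and orientable, and let $f$ be an embedding satisfying the curvature hypothesis of \textup{(a)}. If $\alpha>1/2$, every isometric $C^{1,\alpha}$-embedding $v$ of $\{0\le t< t_0\}$ which extends $f$ satisfies $\langle\bar A,\partial_tv\rangle=A$ on $\Sigma$.
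\end{theorem}

\begin{coro}[Critical Exponent]\label{sharp}
In the situation of Theorem \ref{rigid}, let $3n/5\le k\le n$ and suppose that $|A(X,X)|>|\bar A(X,X)|$ for some $X\in T\Sigma$. Then $f$ extends to one side as an isometric $C^{1,\alpha}$-embedding for every $\alpha<1/2$ and for no $\alpha>1/2$.
\end{coro}

\begin{remark}
We do not know whether $\alpha(n,k)$ is optimal in Theorem \ref{main} for any $k<n$. For surfaces in $\R^3$ it is the exponent $1/3$ of \cite{chi}, so the threshold question in that case is not settled here.
\end{remark}

\subsection{Organization of the Paper}
Section 2 states a relative version of Theorem \ref{main} for adapted short maps and constructs such maps. The proof has two ingredients.

In Section 3 we show that $p$ normal directions suffice to reduce the metric defect in $p$ coordinate directions with almost no growth of second derivatives. The corrugations are concentrated on thin walls in general position. At most $p$ walls meet at a point, so all corrugations can share the same $p$ normals. Alone, this gives the exponent $k/(2n-k)$.

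In Section 4 we use the directions which are not being improved. Splitting off a part $d\vartheta_1^2+\dots+d\vartheta_m^2$ of the defect amounts to passing from $u$ to the map $(u,\vartheta)$ into $\R^{n+k+m}$. For a while we can therefore work with $k+m$ normals, and afterwards the borrowed part is removed with the true ones.

Section 5 carries the resulting stage over to manifolds and iterates it. Section 6 treats embeddings, and Section 7 deduces the main results.

\section{Adapted Short Maps}
Adapted short maps were introduced in \cite{hw}. We use a variant of the quantitative notion of Cao and Sz\'ekelyhidi \cite{cs19,cs22}. Let $M$ be without boundary and fix an auxiliary smooth metric $\gamma$ on $M$.

\begin{definition}
Let $0<\alpha<1$. A $C^1$-immersion $u:M\to\R^{n+k}$ is \emph{$\alpha$-adapted} if there is a continuous function $\rho\ge0$ such that, on $\{\rho>0\}$, both $u$ and $\rho$ are smooth, $g-u^*g_0=\rho^2(\gamma+H)$, and
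\begin{equation}\label{adapted}
|\nabla^j\rho|+\rho|\nabla^jH|+|\nabla^{j+1}u|\le C_j\rho^{1-j/\alpha},\qquad j\ge1,
\end{equation}
with constants that are uniform on compact subsets of charts of $M$.
\end{definition}

\begin{theorem}[Relative $h$-Principle]\label{rel}
Let $0<\alpha'<\alpha<\alpha(n,k)$ and let $K_0\subset M$ be compact. There is $\sigma_*>0$ with the following property. Let $K\subset K_0$ be compact and let $u$ be $\alpha$-adapted, with $\rho\le\sigma_*$, $|H|\le\sigma_*$ and $u^*g_0\ge g/2$ near $K$. Then $u$ is a uniform limit of $C^1$-maps $v$ with $v-u\in C^{1,\alpha'}$ and
\[
v^*g_0=g\ \text{ on }K\cap\{\rho>0\},\qquad v=u,\ dv=du\ \text{ on }\{\rho=0\}.
\]
If $u$ is injective on $K$, the maps $v$ can be chosen injective on $K$.
\end{theorem}

\begin{prop}[Adapted Extensions]\label{construct}
Under the curvature hypotheses of Theorem \ref{ext}, $f$ extends to a smooth immersion $u$ near $\Sigma$ with $\partial_tu=\zeta$ on $\Sigma$. For a suitable $\gamma$ it is $\alpha$-adapted with $H=0$. In case \textup{(a)} this holds for $\alpha\le1/2$ with $\rho=\max\{t,0\}^{1/2}$, and in case \textup{(b)} for $\alpha<1$ with $\rho=|t|$.
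\end{prop}
\begin{proof}
In Fermi coordinates $g=dt^2+g_t$, where $g_t=g|_\Sigma-2tA+O(t^2)$. In case (a) let $u=f+(t-t^2)\zeta$. Then
\[
g-u^*g_0=t\big(4\,dt^2+2(\langle\bar A,\zeta\rangle-A)+O(t)\big),
\]
and we take the bracket for $\gamma$.

In case (b) let $u=f+(t-c_2t^3)\zeta+c_1t^2\zeta'$. Then $g-u^*g_0=t^2\gamma$ with $\gamma$ smooth. On $\Sigma$, the tangential block of $\gamma$ is $2c_1\langle\bar A,\zeta'\rangle$ plus a tensor independent of $c_1$ and $c_2$, the mixed block does not depend on $c_2$, and $\gamma_{tt}=6c_2-4c_1^2|\zeta'|^2$. Choosing first $c_1$ and then $c_2$ large makes $\gamma$ positive definite near $\Sigma$. In both cases \eqref{adapted} follows from the formula for $\rho$.
\end{proof}

\section{Convex Integration along Walls}
\subsection{The Model Problem}
Products of one-forms are symmetric products, and $d\phi^2=\sum_i(d\phi^i)^2$ for vector-valued $\phi$. Let $S$ be the second fundamental form of an immersion. A perturbation with normal part $\phi$ and tangential part $W$, viewed as a one-form, changes the metric to leading order by
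\[
\Q_S(\phi,W)=d\phi^2-2\phi\cdot S+2\sym\nabla W.
\]
As in Inauen and Lewicka \cite{il}, we study this expression for arbitrary $S$ and return to immersions afterwards. For any torsion-free connection,
\begin{equation}\label{add}
d(\psi+v)^2=d\psi^2+dv^2-2v\cdot\nabla^2\psi+2\sym\nabla(v\cdot d\psi).
\end{equation}

In Sections 3 and 4 everything depends on a large parameter $\nu$. Given global coordinates $z$ on $\R^n$, we say that a function or covariant tensor is $O_z(a)$ if all $z$-derivatives of order $j\ge0$ of its $z$-components are bounded by $C_ja$. The constants may depend on fixed parameters and on the constants in the hypotheses, but not on $\nu$. The number of steps in our constructions is independent of $\nu$, so the growth of constants from step to step is harmless.

In this section $\R^n=\R^p\times\R^{n-p}$ has coordinates $(x,y)$, where $1\le p\le n$, and $\partial$ is their flat connection. We write $O_\mu$ for $O_z$ with $z=(\mu x,\mu^2y)$. The word ``components'' refers to $(x,y)$.

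\begin{prop}[Reduction in $p$ Directions]\label{walls}
Let $0<\varepsilon<1/2$. There is an integer $Q$ such that for all large $\nu=L^Q$, with $L$ a power of two, there is a constant symmetric tensor $P$, $|P|\le\nu^\varepsilon$, with the following property. Let $E=O_1(1)$ be a symmetric $2$-tensor. Let $\mathcal L(\phi,W)$ be a symmetric $2$-tensor depending linearly on the values of $\phi$ and $W$, with coefficients $O_1(\nu^{-\varepsilon})$. Then there are $\phi:\R^n\to\R^p$ and $W$ with
\begin{equation}\label{wallseq}
d\phi^2+2\sym\partial W+\mathcal L(\phi,W)=P+E+O_\nu(\nu^{3\varepsilon-4}).
\end{equation}
Moreover $\partial^2\phi=O_\nu(\nu^{2\varepsilon-2})$, and the components of $\phi$, $d\phi$ and $W$ are $O_\nu(\nu^{2\varepsilon})$.
\end{prop}

The proof takes up the rest of the section. Consider the pairs of covectors $(\xi,\eta)$ given by $(dx_a,0)$, $(dx_a+dx_b,0)$ with $a<b$, and $(dx_a,dy_c)$. The tensors $\xi^2+2\xi\eta$ form a basis of the symmetric tensors without $yy$-block. Let $s$ be their number, and enumerate the pairs $s$-periodically as $(\xi_j,\eta_j)$, $j\ge1$. Fix multiples $T,Q$ of $s$ with $\varepsilon T\ge2s$ and $\varepsilon Q\ge2(T+s)$, and put
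\[
\nu_l=L^l,\qquad R=L^T,\qquad\omega_l=\nu_l^{\varepsilon-2}.
\]
A $2$-tensor which is $O_{\nu_{l-1}}(\omega_{l-1})$ is also $O_{\nu_l}(\omega_l)$.

We pass through the levels $l=1,\dots,Q$. The $j$-th corrugation is planned at level $j$ and first added at level $j+T$. At each later level its curvature is pushed into thinner walls.

Frequencies $\mu$ are powers of two in $[1,\nu]$. An \emph{error of frequency $\mu$} is a symmetric $2$-tensor which is $O_\mu(\mu^{2\varepsilon-4})$. Equivalently, its $xx$-, $xy$- and $yy$-components are $O_\mu(\mu^{2\varepsilon-2})$, $O_\mu(\mu^{2\varepsilon-1})$ and $O_\mu(\mu^{2\varepsilon})$. A \emph{small term of frequency $\mu$} is a function or one-form with components $O_\mu(R^2\mu^{2\varepsilon-2})$. Since $R^2\le\nu^\varepsilon$, the operator $\mathcal L$ maps small terms to errors of the same frequency. We write $\approx_l$ for equality up to errors and up to $\sym\partial$ of small terms, of frequencies at least $\nu_l$ and with boundedly many terms for each frequency.

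\subsection{Walls}
Fix a level $l$ and let $X=\nu_lx$. We use two devices from dimension theory, Lebesgue's brick tilings and shifted grids in general position (compare \cite{ostrand}). To each $j\le l$ we attach:
\begin{itemize}
\item a \emph{wall}, which is the union of hyperplanes $\{\xi_j(X)\in t_{j,l}+\Z\}$;
\item a tiling by \emph{bricks} $B_{\mathbf i}=\prod_{a=1}^p[i_a+t_a,\,i_a+t_a+1]$, $\mathbf i\in\Z^p$, where $t_a$ depends on $j,l,a$ and the parities of $i_1,\dots,i_{a-1}$.
\end{itemize}
The finitely many offsets are chosen in $(0,1)$ so that, together with $1$, they are linearly independent over $\mathbb Q$. The hyperplanes of the walls and the hyperplanes $\{X_a\in t_a+\Z\}$ cut $\R^p$ into bounded, relatively open faces. Hyperplanes through a common point have independent covectors, since an integer relation among the covectors would give one among the offsets. So a face $\Delta$ lies in exactly $p-\dim\Delta$ hyperplanes.

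\begin{lemma}[General Position]\label{position}
There are $w_l\in(0,\frac1{10})$ and a $\Z^p$-periodic family of convex open sets $\Omega'_\Delta\Subset\Omega_\Delta$, indexed by the faces $\Delta$ in the wall of $l$, such that:
\begin{enumerate}[\rm(i)]
\item The sets $\{X\in\Omega'_\Delta:\dist(X,\partial\Omega'_\Delta)>w_l\}$ cover the closed $3w_l$-neighborhood of this wall. Sets $\Omega_\Delta$ belonging to different faces of equal dimension are disjoint.
\item For each $j<l$ whose wall comes within $w_l$ of $\Omega_\Delta$, count the bricks of $j$ within $2w_l$ of $\Omega_\Delta$. The total is at most $p-1-\dim\Delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Proceed by increasing dimension. The part of $\Delta$ not yet covered by sets $\Omega'$ lies in a nonempty compact convex subset of $\Delta$. Let $\Omega'_\Delta\Subset\Omega_\Delta$ be thin neighborhoods of this subset, so thin that $\bar\Omega_\Delta$ meets only hyperplanes containing $\Delta$. This gives (i) for small $w_l$. We may also assume that each wall or brick within $2w_l$ of $\Omega_\Delta$ meets $\bar\Omega_\Delta$. It then contains any given point $X\in\Delta\cap\Omega_\Delta$.

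The indices of the bricks of $j$ containing $X$ are the leaves of a tree. A node $(i_1,\dots,i_{a-1})$ has two successors if $X_a\in t_a+\Z$ and one otherwise. Different nodes of equal depth have different parities, so different branchings belong to different hyperplanes. Hence the number of bricks is at most one more than the number of brick hyperplanes of $j$ through $X$. The wall of $j$ accounts for the additional one. Since one of the $p-\dim\Delta$ hyperplanes through $X$ belongs to the wall of $l$, (ii) follows.
\end{proof}

For $j\le l$ put
\[
I_j^l=\{t:\dist(\nu_lt-t_{j,l},\Z)\le w_l\},\quad J_j^l=I_j^j\cap\dots\cap I_j^l,\quad Z_j^l=\{x:\xi_j(x)\in J_j^l\}.
\]
The set $J_j^l\subset\R$ has period $1/\nu_j$, and its density is bounded below independently of $L$.

\subsection{Corrugation}
Fix $j\le Q-T$ and put $\lambda=\nu_{j+T}$.

\begin{lemma}[Profile]\label{profile}
There are smooth functions $F^l:\R\to\mathbb C$, $l\le Q$, of period $1/\nu_j$, which vanish for $l<j+T$ and otherwise satisfy:
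\begin{enumerate}[\rm(i)]
\item $F^l-F^{l-1}=O_{\nu_l}(\lambda\nu_l^{-2})$ is supported in $J_j^{l-1}$, and $(F^l)''=O_{\nu_l}(\lambda)$ is supported in $J_j^l$.
\item For $F=F^Q$ we have $F=O_\nu(1/\lambda)$ and $F'=O_\nu(1)$. The mean of $|F'|^2$ is $2$, and the mean $c$ of $\lambda\Im(\bar FF')$ lies between two positive constants.
\item $(F')^2=\Psi_2''$ for a function $\Psi_2$ with $|\Psi_2|+|\Psi_2'|/\lambda\le C\lambda^{-2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $w=w_{j+T}$, and let $G(t)=\chi(t)e^{it}$ with $\chi\ne0$ real, smooth and supported in $(-\frac w{40},\frac w{40})$. Choose $d\in\frac1L\Z\cap[\frac w{10},\frac w8]$. On each interval of $I_j^{j+T}$ contained in $J_j^{j+T-1}$, with center $t_0$, set
\[
F^{j+T}(t_0+t/\lambda)=\frac{c'}\lambda\big(G(t)+iG(t-d)+iG(t-2d)+G(t-3d)\big),
\]
and let $F^{j+T}=0$ elsewhere. To obtain $F^l$, interpolate $F^{l-1}$ linearly between the centers of the intervals of $I_j^l$, and convolve with an even mollifier of radius $w_l/(2\nu_l)$. This changes the function only within $2/\nu_l$ of $\supp(F^{l-1})''$. By induction, $(F^l)''$ is supported in the middle halves of intervals of $I^l_j$ contained in $J^l_j$, and the estimates in (i) hold.

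These operations are linear and commute with translation by $\frac1{L\lambda}\Z$. So $F$ is given by the same formula, with $G$ replaced by a function which differs from it by $O(1/L)$ in $C^1$ and whose support is larger by $O(1/L)$. This gives (ii) for a suitable $c'$ between two positive constants. The four copies contribute to $(F')^2$ with the signs $+,-,-,+$. Thus $(F')^2$ has vanishing integral and first moment on each interval, which gives (iii).
\end{proof}

Put $B=\lambda^\varepsilon/\nu_j$. Let $0<\delta\le B^2$, and let $\tau$ be a constant covector in the $y$-variables with $|\tau|\le\nu_j$. Let $a$ be a function with
\begin{equation}\label{amp}
a=\sum_{\mu\le\nu_j}a_\mu=O_{\nu_j}(\delta L^{-\varepsilon}),\qquad a_\mu=O_\mu(\mu^{2\varepsilon-2}),\qquad|\tau|a_\mu=O_\mu(\mu^{2\varepsilon-1}).
\end{equation}
Define
\[
b=\sqrt{\delta-a},\qquad\beta=b\,e^{2i\lambda\tau(y)/c},\qquad U^l=\Re\big(\beta F^l(\xi_j(x))\big).
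\]
Each $x$-derivative of $\beta$ costs a factor $\nu_j$ and each $y$-derivative a factor $\lambda\nu_j$. Hence
\begin{equation}\label{beta}
\partial^i\beta=O_\mu\big(B(\nu_j/\mu)^i\big)\qquad\text{for }\mu\ge\lambda,\ i\ge0.
\end{equation}
The next computation extends the usual one for a sinusoidal corrugation, as given for instance in \cite[Section 2]{chil}.

\begin{lemma}[Corrugation]\label{corr}
We have $(dU^Q)^2\approx_j(\delta-a)(\xi_j^2+2\xi_j\tau)$.
\end{lemma}
\begin{proof}
Write $\xi=\xi_j$. Let $\Psi_1,\Psi_3$ be periodic with mean zero, $\Psi_1''=|F'|^2-2$ and $\Psi_3'=\lambda\Im(\bar FF')-c$. From $dU^Q=\Re(\beta F'\xi+Fd\beta)$ we get
\begin{align*}
2(dU^Q)^2={}&b^2|F'|^2\xi^2+\tfrac12(|F|^2)'\xi\,d(b^2)+\tfrac4c(c+\Psi_3')b^2\xi\tau+|F|^2|d\beta|^2\\
&+\Re\big(\beta^2\Psi_2''\xi^2+\tfrac12(F^2)'\xi\,d(\beta^2)+F^2(d\beta)^2\big).
\end{align*}
For $\Psi=\Psi(\xi(x))$, a function $q$ and a one-form $\theta$,
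\[
q\Psi''\xi^2=\Psi\partial^2q+\sym\partial(q\Psi'\xi-\Psi dq),\qquad\Psi'\xi\theta=-\Psi\sym\partial\theta+\sym\partial(\Psi\theta).
\]
Therefore $2(dU^Q)^2-2b^2(\xi^2+2\xi\tau)$ is the sum of a term $\sym\partial W$ and of
\begin{multline}\label{correrr}
-\Psi_1\partial^2a+\tfrac4c\Psi_3\,da\,\tau+|F|^2\big(|d\beta|^2-\tfrac12\partial^2|\beta|^2\big)\\
+\Re\big((\Psi_2-\tfrac12F^2)\partial^2(\beta^2)+F^2(d\beta)^2\big).
\end{multline}

If $|\Psi|\le C\mu_0^{-i}$ and $\Psi^{(i)}=O_\nu(1)$, with $i\in\{1,2\}$, then differences of even mollifications at dyadic scales give $\Psi=\sum_{\mu\ge\mu_0}O_\mu(\mu^{-i})$. By Lemma \ref{profile} this applies
\begin{itemize}
\item with $i=1$ and $\mu_0=\nu_j$ to $\Psi_3$;
\item with $i=2$ and $\mu_0=\nu_j$ to $\Psi_1$, $\Psi_1'/\lambda$ and $\Psi_3/\lambda$;
\item with $i=2$ and $\mu_0=\lambda$ to $|F|^2$, $F^2$, $\Psi_2$ and $\Psi_2'/\lambda$.
\end{itemize}
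The bounds which \eqref{amp} gives for the components of $\partial^2a_\mu$ and $da_\mu\,\tau$ increase geometrically with $\mu$. So $\partial^2a=O_\mu(\mu^{2\varepsilon-2})$ and $da\,\tau=O_\mu(\mu^{2\varepsilon-3})$ for all $\mu\ge\nu_j$. By \eqref{beta}, the other tensors in \eqref{correrr} are $O_\mu(\lambda^{2\varepsilon}\mu^{-2})$ for $\mu\ge\lambda$. Hence \eqref{correrr} is a sum of errors.

Each term of $W$ is a function from the last two lines of the list, times a one-form with components $O_\mu(B^2\lambda\nu_j)$ for $\mu\ge\mu_0$. Since $B^2\lambda\nu_j\le R^2\nu_j^{2\varepsilon}$, $W$ is a sum of small terms.
\end{proof}

\subsection{Proof of Proposition \ref{walls}}
We keep a list of errors. It contains $-E$, with frequency $1$. It also contains all errors in the relations $\approx$ used below, and the images under $\mathcal L$ of the small terms which make up $\phi$ and $W$. Whatever is added to the list at level $l$ has frequency at least $\nu_l$.

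\smallskip\noindent\emph{Amplitudes.}
Let $l_0<Q-T$ be a multiple of $s$. After level $l_0$, all errors with frequencies in $(\nu_{l_0-s},\nu_{l_0}]$ are known. Up to its $yy$-block, write their sum as
\[
\sum_{j=l_0+1}^{l_0+s}a_j(\xi_j^2+2\xi_j\tau_j),\qquad\tau_j=\nu_{l_0}\eta_j,
\]
and put $\delta_j=L^{2s}\nu_{l_0}^{2\varepsilon-2}$. Then \eqref{amp} holds, because $a_j=O_{\nu_{l_0}}(\nu_{l_0-s}^{2\varepsilon-2})$. Also $\delta_j\le L^{4s}\nu_j^{2\varepsilon-2}\le B^2$. This defines $\beta_j$ and $U_j^l$, and we add the terms from Lemma \ref{corr} to the list.

\smallskip\noindent\emph{Inductive statement.}
Starting from $\phi^0=0$, we construct maps $\phi^l$ and, for $j\le\min\{l,Q-T\}$, unit vector fields $e_j^l(x)\in\R^p$ on the $(w_j/\nu_j)$-neighborhood of $Z_j^j$. Let $N_j^l(x)$ be the span of the values of $e_j^l$ on the ball of radius $w_l/\nu_l$ about $x$, and put
\[
V_j^l=\sum_{i=j+T}^l(U_j^i-U_j^{i-1})e_j^{i-1},\qquad\kappa_j^l=\Re\big(\beta_j(F_j^l)''\big)\xi_j^2.
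\]
By Lemma \ref{profile} and \eqref{beta}, both $U_j^l-U_j^{l-1}$ and $\kappa_j^l$ are $O_{\nu_l}(R\omega_l)$. They are supported over $Z_j^{l-1}$ and $Z_j^l$ respectively. We require:
\begin{enumerate}[(A)]
\item $de_j^l=O_{\nu_l}(\nu_j/\nu_l)$.
\item $N_i^l(x)\perp N_j^l(x)$ for $i\ne j$ and $x\in Z_i^l\cap Z_j^l$.
\item For $x\in Z_j^l$ and $e\in N_j^l(x)$, we have $e\cdot\partial^2(\phi^l-V_j^l)=e\cdot\partial^2\phi^j$ at every point $(x,y)$, and the $xx$-block of this tensor vanishes.
\item $\partial^2V_j^l=\kappa_j^le_j^l+O_{\nu_l}(\omega_l)$ and $e_j^l\cdot\partial^2V_j^l=\partial^2U_j^l+O_{\nu_l}(\omega_l/R)$.
\item $\phi^l=\sum_jV_j^l+\sum_{i\le l}\zeta^i$ with $\zeta^i=O_{\nu_i}(\omega_i)$.
\end{enumerate}
From (D) and (E) we get
\begin{equation}\label{hess}
\partial^2\phi^l=\sum_j\kappa_j^le_j^l+O_{\nu_l}(\omega_l).
\end{equation}
The components of $d\phi^l$ and $dU_j^l$ are $O_{\nu_l}(R\nu_l^\varepsilon)$. So whenever we apply \eqref{add} with $v=O_{\nu_l}(R\omega_l)$, both $v$ and $v\cdot d\psi$ are small terms of frequency $\nu_l$.

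We now pass from level $l-1$ to level $l$.

\smallskip\noindent\emph{Step 1: Adding the corrugations.}
For each $j\le l-T$ in turn, add $ue$ to the current map $\psi$, where $u=U_j^l-U_j^{l-1}$ and $e=e_j^{l-1}$. The Hessian of $ue$ takes values in $N_j^{l-1}(x)$ and vanishes off $Z_j^{l-1}$. By (B), it does not affect (C) for the other indices.

By \eqref{hess} at level $j$, the $xy$- and $yy$-components of $\partial^2\phi^j$ are $O_{\nu_j}(\nu_j^{1+\varepsilon})$ and $O_{\nu_j}(\nu_j^{2+\varepsilon})$. Since $\nu_j\le\nu_l/R$, these two blocks are $O_{\nu_l}(\omega_l/R)$. Thus (C), (D) and (A) give
\[
ue\cdot\partial^2\psi=u\,\partial^2U_j^{l-1}+O_{\nu_l}(\omega_l^2),\qquad d(ue)^2=du^2+u^2de^2=du^2+O_{\nu_l}(\omega_l^2).
\]
A tensor $O_{\nu_l}(\omega_l^2)$ is an error of frequency $\nu_l$. Using \eqref{add} twice, we find
\begin{equation}\label{telescope}
d(\psi+ue)^2-d\psi^2\approx_l(dU_j^l)^2-(dU_j^{l-1})^2.
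\end{equation}
In $\partial^2(ue)$, each term with a derivative on $\beta_j$ or $e$ gains a factor $\nu_j/\nu_l\le1/R$. Moreover $e\cdot\partial^2(ue)=\partial^2u-u\,de^2$. So (D) holds at level $l$ with $e_j^{l-1}$ in place of $e_j^l$.

\smallskip\noindent\emph{Step 2: Freezing the old normals.}
Let $j<l$. Mollifying the characteristic functions of the bricks of $j$ at radius $w_l$ gives a partition of unity $\chi_{\mathbf i}$. Let $e_j^l$ be the normalization of
\[
\sum_{\mathbf i}\chi_{\mathbf i}(\nu_lx)\,e_j^{l-1}(\mathbf i/\nu_l).
\]
This shrinks the domain by $O(1/\nu_l)$, for which Step 3 at level $j$ leaves room. We have $e_j^l-e_j^{l-1}=O_{\nu_l}(\nu_j/\nu_l)$, which gives (A). For large $L$, $N_j^l(x)\subset N_j^{l-1}(x)$, so (B) and (C) persist.

Statement (D) is trivial for $l<j+T$. Otherwise the change of $e_j$ is $O_{\nu_l}(1/R)$, and $(e_j^l-e_j^{l-1})\cdot e_j^l=\frac12|e_j^l-e_j^{l-1}|^2=O_{\nu_l}(R^{-2})$. The first of these facts gives the first half of (D). Both together then show $(e_j^l-e_j^{l-1})\cdot\partial^2V_j^l=O_{\nu_l}(\omega_l/R)$, which gives the second half. In particular the current map $\psi$ satisfies \eqref{hess}. If $l>Q-T$, we set $\phi^l=\psi$ and the level is finished.

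\smallskip\noindent\emph{Step 3: Choosing the new normal.}
For a face $\Delta$ in the wall of $l$, let $N_\Delta$ be the span of all $N_j^l(x)$ with $j<l$, $x\in Z_j^l$ and $\nu_lx\in\Omega_\Delta$. By Step 2 and Lemma \ref{position}(ii),
\[
\dim N_\Delta^\perp\ge\dim\Delta+1.
\]
We choose unit vectors $e_\Delta\in N_\Delta^\perp$ by increasing dimension. Consider the families of faces of distinct dimensions less than $\dim\Delta$ whose sets $\Omega$ meet $\Omega_\Delta$. Their number is bounded. For each family there is a unit vector in $N_\Delta^\perp$ orthogonal to the vectors already chosen for its faces. Take $e_\Delta$ such that its scalar products with these unit vectors are bounded away from zero. Then, for each $X$, the vectors $e_\Delta$ with $X\in\Omega_\Delta$ are linearly independent, with uniform bounds.

By \eqref{hess}, $e_\Delta\cdot\partial^2\psi=O_{\nu_l}(\omega_l)$ over $\Omega_\Delta$. Subtract from $e_\Delta\cdot\psi$ its first-order Taylor polynomial in $x$ at a point of this convex set. The difference $g_\Delta$ is $O_{\nu_l}(\omega_l)$ there. We claim that there is a map $\zeta^l=\sum_\Delta\zeta_\Delta e_\Delta$, with $\zeta_\Delta=O_{\nu_l}(\omega_l)$ supported over $\Omega_\Delta$, such that
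\[
e_\Delta\cdot\zeta^l=-g_\Delta\qquad\text{over }\Omega'_\Delta.
\]
Indeed, near a point $X$ we solve these linear equations in the span of the $e_\Delta$ with $X\in\bar\Omega'_\Delta$. The local solutions are glued with a fixed periodic partition of unity.

Set $\phi^l=\psi+\zeta^l$. Since $\zeta^l\cdot\partial^2\psi=O_{\nu_l}(\omega_l^2)$, \eqref{add} gives
\begin{equation}\label{clean}
(d\phi^l)^2\approx_ld\psi^2.
\end{equation}
Property (C) for $j<l$ is preserved, because $e_\Delta\perp N_\Delta$. Finally let $\chi_\Delta$ be a periodic partition of unity subordinate to the cover in Lemma \ref{position}(i). On the $3w_l$-neighborhood of the wall, let $e_l^l$ be the normalization of $\sum\chi_\Delta(\nu_lx)e_\Delta$. Then $N_l^l(x)$ lies in the span of the $e_\Delta$ with $\nu_lx\in\Omega'_\Delta$. For these faces $e_\Delta\cdot\phi^l$ is affine in $x$. So (A), (B) and (C) hold for $j=l$, and the induction is complete.

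\smallskip\noindent\emph{Conclusion.}
Let $\phi=\phi^Q$ and $P=\sum_j\delta_j(\xi_j^2+2\xi_j\tau_j)$, so that $|P|\le CL^{2s}\le\nu^\varepsilon$. Add up \eqref{telescope} and \eqref{clean}, apply Lemma \ref{corr}, and collect the symmetric gradients in $W$. By the choice of the $a_j$,
\[
d\phi^2+2\sym\partial W+\mathcal L(\phi,W)-E-P
\]
is the sum of the listed errors with frequency above $\nu_{Q-T-s}$ and of the $yy$-blocks of the others. This sum is $O_\nu(L^{2(T+s)}\nu^{2\varepsilon-4})$, which proves \eqref{wallseq}. The remaining bounds follow from \eqref{hess}, the bound for $d\phi^l$ and $R^2\le\nu^\varepsilon$.\qed

\section{Borrowing Codimension from the Defect}
\subsection{States}
Now $\nabla$ is the standard connection of $\R^n$, and $|\cdot|$ is the operator norm on matrices. We consider pairs $(D,S)$ of symmetric $2$-tensors, where $D$ is the defect and $S$ has values in $\R^p$. A \emph{move} $(\phi,W)$ replaces such a pair by
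\[
\big(D-\Q_S(\phi,W),\,S+\nabla^2\phi\big).
\]
By \eqref{add}, two successive moves $(\phi,W)$ and $(\phi',W')$ have the same effect as the move $(\phi+\phi',W+W'-\phi'\cdot d\phi)$.

Fix $\sigma_0>0$ and covectors $\xi_1,\dots,\xi_{s_n}$ such that every symmetric matrix within $3\sigma_0$ of $\id$ equals $\sum a_i^2\xi_i^2$, with $a_i>0$ depending smoothly on the matrix (see \cite{cds}).

\begin{definition}
A \emph{state with $p$ normals} consists of a pair $(D,S)$, global coordinates $z$ on $\R^n$ and a number $h>0$ such that
\[
D=O_z(h^2),\qquad S=O_z(h),\qquad\nabla^2z_i=O_z(1),
\]
and the matrix of $h^{-2}D$ in the coordinates $z$ is within $2\sigma_0$ of $\id$. We put $Y_i=hz_i$.
\end{definition}
Thus $D$ is close to $\sum dY_i^2$, and our aim is to make all $dY_i$ small without decreasing $h$ too much. The Christoffel symbols of $\nabla$ in the coordinates $z$ are $\Gamma^i=-\nabla^2z_i$. The first lemma is the classical stage of Nash and Kuiper.

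\begin{lemma}\label{polish}
Given a state, $\kappa\ge1$ and a constant symmetric matrix $P_0$ with $|P_0|\le\sigma_0$, put $z'=\kappa^{s_n+1}z$ and $h'=\kappa^{-s_n-1}h$. There is a move with $\phi=O_{z'}(h)$ after which, in the coordinates $z'$ and uniformly in $\kappa$,
\[
D=h'^2\big(P_0+O_{z'}(1/\kappa)\big),\qquad S=O_{z'}(h'/\kappa),\qquad\nabla^2z'_i=O_{z'}(1/\kappa).
\]
\end{lemma}
\begin{proof}
By scaling we may take $h=1$. In the coordinates $z$ write $D-P_0=\sum a_i^2\xi_i^2$. For $i=1,\dots,s_n$ apply, in the first normal direction, the move
\[
\phi_i=\frac{\sqrt2\,a_i}{\kappa^i}\sin(\kappa^i\xi_i(z)),\qquad W_i=-\frac{a_i^2}{4\kappa^i}\sin(2\kappa^i\xi_i(z))\,\xi_i.
\]
Before this move the components of $S$ are $O_{\kappa^{i-1}z}(\kappa^{i-1})$. So the components of $\Q_S(\phi_i,W_i)-a_i^2\xi_i^2$ are $O_{\kappa^iz}(1/\kappa)$. Passing to $z'$ gives the claim.
\end{proof}

Let $c_n=6s_n+7$ and $0<\varepsilon<1/c_n$. From now on $\nu$ runs through values for which Proposition \ref{walls} holds for all $p\le n$.

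\begin{lemma}[Round]\label{round}
Given a state with $p$ normals and a set $G$ of $p$ indices, there is a move with $\phi=O_{z'}(h)$ leading to a state with $D=h'^2(\id+O_{z'}(\nu^{-\varepsilon}))$ and
\[
h'=\nu^{-2-c_n\varepsilon}h,\qquad Y_i'=\nu^{-1-\varepsilon}Y_i\ \ (i\in G),\qquad Y_i'=\nu^{-\varepsilon}Y_i\ \ (i\notin G).
\]
\end{lemma}
\begin{proof}
Take $P$ from Proposition \ref{walls}, with the indices in $G$ as the $x$-directions, and let $P'=P+\nu^{4\varepsilon-4}(\nu^2dx^2+\nu^4dy^2)$. Apply Lemma \ref{polish} with $\kappa=\nu^{6\varepsilon}$ and $P_0=\nu^{-6\varepsilon}P'$. Call the new coordinates $(x,y)$, and let $h_1$ be $\nu^{-3\varepsilon}$ times the new value of $h$. Then
\[
D=h_1^2(P'+E),\qquad E=O_1(1),\qquad S=O_1(h_1\nu^{-3\varepsilon}),\qquad\Gamma=O_1(\nu^{-6\varepsilon}).
\]
Apply Proposition \ref{walls} with $\mathcal L(\phi,W)=-2\phi\cdot S/h_1-2\sum W_i\Gamma^i$, and make the move $(h_1\phi,h_1^2W)$. With $z'=(\nu x,\nu^2y)$ and $h'=\nu^{2\varepsilon-2}h_1$, \eqref{wallseq} gives the formula for $D$. Each of $S$, $h_1\partial^2\phi$ and $h_1\sum\Gamma^i\partial_i\phi$ is $O_{z'}(h')$, and $\nabla^2z'_i=O_{z'}(1)$.
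\end{proof}

\subsection{The Model Stage}
\begin{prop}\label{cycle}
Let $0<\alpha<\alpha(n,k)$. There are $b>a>\alpha b$ such that the following holds for a sequence of values $\nu\to\infty$. Suppose that $(D,S)$ is a state with $k$ normals for the standard coordinates and $h=1$. Then there is a move $(\phi,W)$ such that, for all $j\ge0$,
\[
|\nabla^j\phi|+\nu^{a-b}|\nabla^{j+2}\phi|+\nu^{2a}\big|\nabla^j\big(D-\Q_S(\phi,W)\big)\big|\le C_j\nu^{bj}.
\]
Moreover $|\nabla^jW|$ is bounded in terms of $j$, $\nu$ and the constants of the state.
\end{prop}
\begin{proof}
The index $c$ runs from $1$ to $m$.

\smallskip\noindent\emph{Splitting the defect.}
Apply Lemma \ref{polish} with $\kappa=\nu^9$ and $P_0=\frac{\sigma_0}2(\sum_cdz_c^2+\nu^{-8}\id)$. Multiply the resulting $h$ by $\nu^{-4}\sqrt{\sigma_0/2}$, and put $\vartheta_c=\nu^4Y_c$. Then $|d\vartheta_c|\le1$ and $|dY_i|\le1$, and we are in the following situation:
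\begin{itemize}
\item[$(*)$] $D=\sum_cd\vartheta_c^2+\hat D$, where $\vartheta_c=\lambda Y_c$ for a number $\lambda\ge\nu^4$. With $\hat S=(S,\nabla^2\vartheta)$, the data $(\hat D,\hat S,z,h)$ form a state with $k+m$ normals, and $\hat D=h^2(\id+O_z(\nu^{-\varepsilon}))$.
\end{itemize}

\smallskip\noindent\emph{Rounds with $k+m$ normals.}
Assume $(*)$. Let $G\subset\{m+1,\dots,n\}$ have $k+m$ elements, which is possible since $k+2m\le n$. Lemma \ref{round} gives a move $((\phi,\theta),\hat W)$ from $(\hat D,\hat S)$ to a pair $(\hat D',\hat S')$, where $\theta$ has values in $\R^m$. Put $\vartheta'=\vartheta+\theta$. By \eqref{add},
\[
D-\Q_S(\phi,\hat W-\theta\cdot d\vartheta)=\sum_c(d\vartheta'_c)^2+\hat D',\qquad\hat S'=(S+\nabla^2\phi,\nabla^2\vartheta').
\]
So the round is realized by a move of $(D,S)$, which uses only $k$ normals.

To restore $(*)$, put $\lambda'=\nu^\varepsilon\lambda$, so that $\vartheta_c=\lambda'h'z'_c$. Since $\theta=O_{z'}(h)$ and $h\le\nu^3h'$,
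\[
z_c'':=\frac{\vartheta'_c}{\lambda'h'}=z_c'+O_{z'}(1/\nu),\qquad\nabla^2z_c''=O_{z'}(1/\lambda').
\]
Replacing $z_c'$ by $z_c''$ thus gives global coordinates with the same classes $O$, and $(*)$ holds again. During a bounded number of such rounds all $|dY_i|$ stay bounded. Hence $|d\theta|\le Ch|dz'|\le C\nu^3$, and $|d\vartheta_c|\le C\nu^3$ throughout.

\smallskip\noindent\emph{Rounds with $k$ normals.}
After these rounds replace $z_c$ by $\lambda z_c=\vartheta_c/h$. By $(*)$, $(D,S,z,h)$ is now a state with $k$ normals, and $Y_c=\vartheta_c$. We continue with rounds of Lemma \ref{round} in which $G\supset\{1,\dots,m\}$. This is possible since $m\le k$.

\smallskip\noindent\emph{Counting.}
Let $N$ be a large integer. In the rounds of the first kind, let $G$ run $N(n-k)$ times through the $n-m$ cyclic shifts of a subset of $\{m+1,\dots,n\}$ with $k+m$ elements. In those of the second kind, let $G\setminus\{1,\dots,m\}$ run $N(k+m)$ times through the cyclic shifts of a subset with $k-m$ elements.

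There are $N(n-m)(n+m)$ rounds in all. Every index belongs to $G$ in exactly $N(n-m)(k+m)$ of them. In the final state, therefore, $|dY_i|\le C\nu^{-a}$ and $h$ is a constant multiple of $\nu^{-a-b}$, where
\[
a=N(n-m)(k+m)-3,\qquad a+b=(2+c_n\varepsilon)N(n-m)(n+m)+9s_n+13.
\]
We have $b>a$, and $a/b\to\alpha(n,k)$ as $\varepsilon\to0$ and $N\to\infty$. Fix $\varepsilon$ and $N$ with $a>\alpha b$.

The final coordinates satisfy $|dz|\le C\nu^b$ and $\Gamma=O_z(1)$. So an $i$-tensor which is $O_z(1)$ has its $j$-th covariant derivative bounded by $C_j\nu^{b(i+j)}$. Apply this to the final $D/h^2$ and $S/h$, and to the total move $\phi$. The latter is $O_z(1)$, because the coordinates have only been expanded or slightly perturbed. This gives the estimate. Finally $W$ is a finite sum of the terms above, all bounded as claimed.
\end{proof}

\begin{prop}[Model Stage]\label{model}
Let $0<\alpha<\alpha(n,k)$. There is $r\ge1$ such that for all $C_0,\sigma'>0$ there are arbitrarily large $\Lambda$ with the following property. If $S$ has values in $\R^k$, $|D-\id|\le\sigma_0$ and $\|D\|_{C^r}+\|S\|_{C^r}\le C_0$, then there are smooth $\phi$ and $W$ with
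\begin{gather*}
|\nabla^j\phi|\le\sigma'\Lambda^j,\qquad|\nabla^{j+2}\phi|\le\sigma'\Lambda^{j+1-\alpha},\\
\big|\nabla^j\big(D-\Q_S(\phi,W)\big)\big|\le\sigma'\Lambda^{j-2\alpha}
\end{gather*}
for $0\le j\le r$. The norm $\|W\|_{C^{r+2}}$ is bounded in terms of $\Lambda$ and $C_0$.
\end{prop}
\begin{proof}
Choose $\eta>0$ with $a>\alpha(b+\eta)$, and $r\ge2a/\eta$. Put $\ell=\nu^{-\eta}$ and $\Lambda=\nu^{b+\eta}$, so that $\nu^{-a}=o(\Lambda^{-\alpha})$. Let $\bar D,\bar S$ be mollifications at scale $\ell$, with a kernel whose moments of orders $1,\dots,r$ vanish. For $j\le r$,
\[
|\nabla^j(D-\bar D)|+|\nabla^j(S-\bar S)|\le C\ell^{r-j}\le C\nu^{-2a}\Lambda^j.
\]
Proposition \ref{cycle} applies to $\bar D(\ell\,\cdot)$ and $\ell\bar S(\ell\,\cdot)$, and gives a move $(\tilde\phi,\tilde W)$. For large $\nu$, the maps $\phi=\ell\tilde\phi(\cdot/\ell)$ and $W=\ell\tilde W(\cdot/\ell)$ have the required properties.
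\end{proof}

\section{Iteration}
We turn to Theorem \ref{rel} and call the given map $u_0$. The passage from the model problem to immersions follows the idea of \cite{il}, and the localization follows that of \cite{cs22}.

Cover $K_0$ by finitely many closed coordinate balls, each inside a larger one on which $|\gamma-\id|\le\sigma_0/2$. On each larger ball fix a smooth orthonormal $k$-frame which is almost normal to $u_0$. There is $c_0>0$, independent of $u_0$, with the following property. If $|\nabla\bar u-\nabla u_0|\le2c_0$ at a point near $K$, then projection and orthonormalization turn this frame into a normal frame $N_1,\dots,N_k$ of $\bar u$. It depends smoothly on $\nabla\bar u$ and the fixed frame, with uniform bounds.

\subsection{Stage}
We work in one chart and take $r$ from Proposition \ref{model}. Let $\Theta\ge1$ be a constant and $g-u^*g_0=\rho^2(\gamma+H)$. We say that $(u,\rho)$ has \emph{frequency $\mu$} at a point if there
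\[
|\nabla^j\rho|\le\rho\mu^j/\Theta,\qquad|\nabla^{j+1}u|\le\rho\mu^j,\qquad|\nabla^jH|\le\mu^j,
\]
for $j$ from $1$ to $r+2$, $r+1$ and $r$ respectively.

\begin{prop}[Stage]\label{stage}
Given $\sigma,C_1>0$, there are $\Lambda,\Theta,\delta_*,C$, independent of $u_0$ and with $\Lambda^\alpha\ge3$, such that the following holds. Let $\delta\le\delta_*$ and $\delta'=\Lambda^{-2\alpha}\delta$, and let $\mu\sqrt{\delta'}$ exceed a constant depending on $u_0$. Let $\chi,\tilde\chi\ge0$ be smooth, with $\chi$ supported near $K$,
\[
\chi^2+\tilde\chi^2=1,\qquad|\nabla^j\chi|+|\nabla^j\tilde\chi|\le C_1\mu^j/\Theta\quad(1\le j\le r+2).
\]
On the $(1/\mu)$-neighborhood of $\supp\chi$, suppose that $(u,\rho)$ has frequency $\mu$ and
\[
\tfrac32\delta'\le\rho^2\le3\delta,\qquad|H|\le\sigma_0/6,\qquad|\nabla u-\nabla u_0|\le c_0.
\]
Put $\rho'^2=\tilde\chi^2\rho^2+\chi^2\delta'$. Then there is a smooth $v$, vanishing with its gradient where $\chi=0$, such that
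\begin{equation}\label{increment}
|\nabla^jv|\le C\sqrt\delta\,\mu^{j-1},\qquad j=0,1,2,
\end{equation}
and $(u+v,\rho')$ has frequency $\Lambda\mu$ on $\supp\chi$. The new tensor $H'$ satisfies $|H'|\le|H|+\sigma$, and $|H'|\le\sigma$ where $\chi=1$.
\end{prop}
\begin{proof}
Dilate domain and target by $\mu$. Then $\mu=1$, and the derivatives of $\gamma$ and of the fixed frame of orders $1$ to $r+2$ are at most $\rho$. Let $\bar u$ be the mollification of $u$ at a scale $\ell\le1/4$. On the $\frac12$-neighborhood of $\supp\chi$, the derivatives of $\nabla\bar u$ and $N_i$ of orders $1$ to $r+1$ are at most $C\rho$, and those of order $r+2$ are at most $C\rho/\ell$. Also $|\nabla^{j+1}(u-\bar u)|\le C\ell\rho$ for $j\le r$. Put
\[
\hat\rho^2=\rho^2-\delta'\ge\rho^2/3,\qquad D=\gamma+\rho^2H/\hat\rho^2,\qquad S^i=N_i\cdot\nabla^2\bar u/\hat\rho,
\]
so that $g-u^*g_0=\delta'\gamma+\hat\rho^2D$. Extend $D-\id$ and $S$ to $\R^n$ with a cut-off at unit scale. The hypotheses of Proposition \ref{model} hold, with $C_0$ independent of $\Lambda$, $\Theta$ and $\ell$. Take $\phi$ and $W$ from there and let
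\[
v=\chi\hat\rho\sum_i\phi^iN_i+\chi^2\hat\rho^2\,\nabla\bar u(\nabla\bar u^T\nabla\bar u)^{-1}W.
\]
The constants are chosen in this order: $\sigma'$ small, $\Lambda$ large, $\ell$ and $1/\Theta$ small, $\delta_*$ small. We write $o(1)$ for terms which, with their derivatives up to order $r$, are bounded by $C(\Lambda)(\ell+1/\Theta)+C(\Lambda,\ell)\sqrt{\delta_*}$.

We have $\sym(\nabla\bar u^T\nabla v)=\sym\nabla(\nabla\bar u^Tv)-v\cdot\nabla^2\bar u$ and $\nabla\bar u^Tv=\chi^2\hat\rho^2W$. Hence
\[
(u+v)^*g_0-u^*g_0=\chi^2\hat\rho^2(d\phi^2+2\sym\nabla W)-2\chi\hat\rho^2\phi\cdot S+\rho^2o(1).
\]
Since $\rho^2\le3\Lambda^{2\alpha}\rho'^2$, this gives
\[
H'=\frac{\tilde\chi^2\rho^2}{\rho'^2}H+\frac{\chi^2\hat\rho^2}{\rho'^2}\big(D-\Q_S(\phi,W)\big)+\frac{2\chi(1-\chi)\hat\rho^2}{\rho'^2}\phi\cdot S+o(1).
\]
The three coefficients are at most $1$, $3\Lambda^{2\alpha}$ and $2$, and their derivatives are at most $C(\Lambda)/\Theta$. Therefore
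\[
|\nabla^jH'|\le|\nabla^jH|+C(r,C_0)\sigma'\Lambda^j+o(1),\qquad0\le j\le r,
\]
and the first term is absent where $\chi=1$. This proves the claims on $H'$. Next, for $1\le j\le r+1$,
\[
|\nabla^{j+1}(u+v)|\le\rho\big(1+C\sigma'\Lambda^{j-\alpha}+o(1)\big)\le\rho'\Lambda^j,
\]
because $\alpha<1$. Finally, $\rho'$ is the length of the vector $(\tilde\chi\rho,\chi\sqrt{\delta'})$, whose derivatives are at most $C\Lambda^\alpha\rho'/\Theta$ with $C$ independent of $\Lambda$. For $\Theta\ge\Lambda$ this gives $|\nabla^j\rho'|\le C'\Lambda^\alpha\rho'/\Theta\le\Lambda\rho'/\Theta$. Estimate \eqref{increment} follows from the formula for $v$.
\end{proof}

\subsection{Passage to the Limit}
We treat the coordinate balls one after another. Let $K'$ be the intersection of $K$ with one of them. Suppose that the current pair $(u,\rho)$ satisfies \eqref{adapted} for the orders of derivatives in the definition of frequency. For large $\kappa$, it then has frequency $\kappa\rho^{-1/\alpha}$ at all points near $K'$ where $\rho>0$. Put
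\[
\delta_q=\sigma_*^2\Lambda^{-2\alpha q},\qquad\mu_q=\kappa\,\delta_{q+1}^{-1/(2\alpha)},\qquad d_q=\Theta/\mu_q,
\]
so that $\mu_{q+1}=\Lambda\mu_q$ and $\mu_q\sqrt{\delta_{q+1}}\ge\kappa$. Starting from $(u,\rho)$, we construct pairs $(u^q,\rho_q)$ such that near $K'$:
\begin{enumerate}[(i)]
\item $(u^q,\rho_q)$ has frequency $\mu_q$ wherever $\rho_q^2\ge\delta_{q+1}$;
\item $\rho_q^2\le3\delta_q$ within distance $3d_q$ of $K'$.
\end{enumerate}

Fix a smooth $\psi:\R\to[0,1]$ with $\psi=0$ on $(-\infty,2]$ and $\psi=1$ on $[3,\infty)$. Let $\eta_q$ be a cut-off at scale $d_q$ which is $1$ within $d_q$ of $K'$ and $0$ beyond $2d_q$. Let $\chi_q$ and $\tilde\chi_q$ be the sine and cosine of $\frac\pi2\eta_q\psi(\rho_q^2/\delta_{q+1})$. By (i), they satisfy the hypothesis of Proposition \ref{stage} with $C_1=C_1(n,r)$. Also by (i), $\rho_q^2\ge\frac32\delta_{q+1}$ within $1/\mu_q$ of $\supp\chi_q$, since $\Theta$ is large. The proposition gives $(u^{q+1},\rho_{q+1})$.

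Property (i) persists at the points just treated, at those treated earlier, and at those not yet treated. For (ii), note that $\rho_{q+1}\le\rho_q$, and that $\rho_{q+1}^2=\delta_{q+1}$ where $\eta_q=1$ and $\rho_q^2\ge3\delta_{q+1}$.

Two hypotheses remain to be checked. At a given point, each of the factors $\eta_q$ and $\psi(\rho_q^2/\delta_{q+1})$ lies strictly between $0$ and $1$ for at most one $q$. So $|H|$ grows by at most $3\sigma$ during the whole sequence. By \eqref{increment}, $\nabla u$ changes by at most $C\sigma_*$, independently of $\kappa$. The number of balls is fixed, so we can choose first $\sigma$ and then $\sigma_*$ such that $|H|\le\sigma_0/6$ and $|\nabla u-\nabla u_0|\le c_0$ hold throughout.

By \eqref{increment} and interpolation,
\[
\|u^{q+1}-u^q\|_{C^{1,\alpha'}}\le C\delta_q^{1/2}\mu_q^{\alpha'}\le C(\kappa)\,\delta_q^{(1-\alpha'/\alpha)/2}.
\]
So $u^q-u$ converges in $C^{1,\alpha'}$, and the limit has $C^0$-norm at most $C/\kappa$. The functions $\rho_q$ converge uniformly to a function which vanishes on $K'$. Hence the limit map is isometric on $K'\cap\{\rho>0\}$. Neither the map nor its differential has changed on $\{\rho=0\}$.

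Off $K'$ the construction is locally finite. A point last treated in the $q$-th stage has frequency $\mu_{q+1}$ and $\rho_{q+1}^2\le3\delta_q$. So the limit again satisfies \eqref{adapted} for the required orders, and we can proceed to the next ball. After the last ball we have a map $v$ as in Theorem \ref{rel}, except for the statement on injectivity.

\section{From Immersions to Embeddings}
Let $u_0$ be injective on $K$. Decreasing $\sigma_*$, we have $|dv-du_0|_g\le1/4$ for all choices of $\kappa$. Since $u_0$ is $C^1$ and $u_0^*g_0\ge g/2$ near $K$, there is $d>0$ such that $|u_0(x)-u_0(x')|\ge\frac12\dist(x,x')$ for all $x,x'\in K$ with $\dist(x,x')\le d$. So $v$ separates such points. For the other pairs, $|u_0(x)-u_0(x')|$ has a positive lower bound, and $v$ separates them once the constants $\kappa$ are large. This completes the proof of Theorem \ref{rel}.\qed

\section{Applications}
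\begin{proof}[Proof of Theorem \ref{main}]
If $M$ has a boundary, extend $g$ and $u$ to a collar. Take $\gamma=g$ and $K=K_0=M$, and let $\sigma_*$ be given by Theorem \ref{rel} for an exponent between $\alpha$ and $\alpha(n,k)$. Choose $0<\delta\le\sigma_*^2$ so small that $u$ is short for $(1-\delta)g$. The Nash--Kuiper theorem for this metric, followed by smoothing, gives a smooth immersion (embedding) $u_0$ close to $u$ with $g-u_0^*g_0=\delta(g+H)$ and $|H|\le\sigma_*$. It is adapted with the constant function $\rho=\sqrt\delta$, and Theorem \ref{rel} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ext} and Corollary \ref{sharp}]
Replace $M$ by the neighborhood of $\Sigma$ from Proposition \ref{construct}, and let $K_0$ be a smaller compact neighborhood. The map $u$ found there is adapted for an exponent between $\alpha$ and $\alpha(n,k)$. For small $t_0$, the hypotheses of Theorem \ref{rel} hold with $K=\{|t|\le t_0\}$, and $u$ is injective on $K$ if $f$ is injective. Since $\rho=0$ on $\Sigma$, the resulting map has $v=f$ and $\partial_tv=\zeta$ there. This proves the theorem.

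If $k\ge3n/5$, part (a) covers every $\alpha<1/2$. For $\alpha>1/2$, Theorem \ref{rigid} and $|\partial_tv|=1$ would give $|A(X,X)|\le|\bar A(X,X)|$ for all $X$.
\end{proof}

\begin{example}[Expanding Spheres]
This example is taken from \cite{hw}. Near $\Sigma=S^{n-1}$ let $g=dt^2+\Psi(t)g_{S^{n-1}}$, with $\Psi(0)=1$ and $\Psi'(0)>2$. Let $f$ be the standard inclusion and $\zeta$ the outward radial field. Then $A=-\frac12\Psi'(0)g_{S^{n-1}}$ and $\bar A=-g_{S^{n-1}}\zeta$. Corollary \ref{sharp} applies, so the critical exponent for outward extensions is $1/2$ whenever $3n/5\le k\le n$, for instance for $n=5$ in $\R^8$.
\end{example}

\begin{example}[Spheres in Small Balls]
If $(3n+2)/5\le k<n$, then $\alpha(n,k)>1/2$. The unit sphere $S^n$ therefore has isometric $C^{1,\alpha}$-embeddings with $\alpha>1/2$ into arbitrarily small balls of $\R^{n+k}$, although by \cite{jac73} it has no such embedding of class $C^2$. For $S^6$ in $\R^{10}$, every $\alpha<5/9$ is possible.
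\end{example}

\end{document}
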